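\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{Div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{hyp}{Hypothesis}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{A universal $L^1$--$L^\infty$ estimate for large solutions of
the Fokker--Planck--Boltzmann equation in the whole space}
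\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Boltzmann equation with velocity diffusion on
$\R^3\times\R^3$, for hard spheres and for cutoff hard or Maxwellian
potentials. We prove that, after a waiting time, solutions built by the
DiPerna--Lions approximation obey the same $L^1$--$L^\infty$ estimate as
the linear Kolmogorov equation: they are bounded by a multiple of
$t^{-6}$, and they are analytic in position and velocity. The waiting
time is at most $C(1+M^{1/3}+E^{1/4}+X^{1/6})$, where $M$, $E$, $X$ are
the initial mass, energy and moment of inertia. No smallness or
pointwise bound is assumed, and no constant depends on the initial
entropy. The main new tool is a bound on the collision operator over
sublevel sets, in terms of the entropy dissipation and the determinant
of the mass-momentum tensor.
\end{abstract}

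\tableofcontents

\section{Introduction}

For the spatially inhomogeneous Boltzmann equation there is a wide gap
between the solutions that can be constructed from large data and those
that are known to be regular. The gap remains when the particles are
also subject to a Brownian force. The model is then the
\emph{Fokker--Planck--Boltzmann equation}
\begin{equation}\label{eq:FPB}
\partial_t f+v\cdot\nabla_x f-\Delta_v f=Q(f,f),
\qquad t>0,\quad x,v\in\R^3,
\end{equation}
for a density $f=f(t,x,v)\ge0$. Here $Q(g,h)=Q^+(g,h)-g\,\nu(h)$, with
\[
Q^+(g,h)=\int_{\R^3}\int_{S^2}B\,g'h'_*\dd\sigma\dd v_*,\qquad
\nu(h)=\int_{\R^3}\int_{S^2}B\,h_*\dd\sigma\dd v_* .
\]
As usual, $h_*$, $g'$ and $h'_*$ are values at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
The left hand side of \eqref{eq:FPB} is Kolmogorov's operator, whose
semigroup maps $L^1$ into $L^\infty$ with norm $Ct^{-6}$. It is natural
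to ask whether this smoothing survives the collisions. The difficulty is
that $Q$ is quadratic and local in $x$, so in a dense region it is much
stronger than the diffusion. We know of the following results.

\begin{enumerate}
\item DiPerna and Lions \cite{DL} introduced renormalised solutions for
\eqref{eq:FPB}, and proved that they exist globally for large data with
finite mass, energy, moment of inertia and entropy. Their theory does
not give boundedness of the solution at any time.

\item Global solutions near vacuum were constructed by Hamdache
\cite{Ham}; see \cite{HLN} for their stability in $L^1$. This theory
needs pointwise smallness of the data.

\item Strong solutions near a Maxwellian were studied in \cite{LM} and,
with a friction term, in \cite{XWW}. The perturbation must be small in a
Sobolev norm.

\item For related collisional equations there are regularity results for
large data under an additional mechanism: assumed bounds on the
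hydrodynamic fields \cite{IS}, the Pauli exclusion principle \cite{GH},
or dependence on one space variable only \cite{Zhu}.
\end{enumerate}

We show that solutions of \eqref{eq:FPB} with arbitrarily large data are
analytic after an explicit time, and that they then decay at the linear
rate. This is a counterpart of Leray's eventual regularity theorem for
the Navier--Stokes equations \cite{Leray}. To our knowledge even
eventual boundedness was open for \eqref{eq:FPB}.

By scaling, large times correspond to solutions which are small in a
weighted $L^1$ norm. Solutions which are small in a pointwise norm are
governed by the linear part of the equation, so the task is to pass from
the first kind of smallness to the second. We write $f=g+w$, where $g$
is pointwise small and $w$ is small only in $L^1$. Splittings of this
type go back at least to Calder\'on \cite{Cal}. Ours is chosen so that
$w$ is nonnegative and nearly satisfies the conservation laws and the
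$H$-theorem. From these we deduce that, over a suitable short time
interval, most particles of $w$ do not collide. Those particles are
smoothed by the linear flow and can be moved into $g$. Repeating the
operation makes $w$ disappear in finite time.

Section \ref{sec:prelim} contains the assumptions, the main theorem and
some basic tools. Section \ref{sec:small} deals with pointwise small
solutions. In Section \ref{sec:levels} we prove the estimate on the
collision operator, together with a hypoelliptic estimate adapted to it.
These give spatial regularity of $w$ in Section \ref{sec:split}. The
iteration is carried out in Section \ref{sec:extinction}.

\section{Preliminaries and main results}\label{sec:prelim}

\paragraph{Notation.}
We write $z=(x,v)$, $\jp{x}=(1+|x|^2)^{1/2}$ and
$\omega(z)=1+|x|^2+|v|^2$. For a function $q$ on $\R^6$ we set
$\rho_q=\int q\dd v$ and
\[
\|q\|_\omega=\int\omega|q|\dd z,\qquad
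\|q\|_*=\sum_{j\in\mathbb{Z}^6}\omega(j)\,\|q\|_{L^\infty(j+[0,1]^6)} .
\]
The first norm is also used for measures. Up to a constant, the second
one dominates $\|q\|_\omega$, $\|\omega q\|_\infty$ and
$\sup_x\int\omega|q|\dd v$. We put
$\cT=\partial_t+v\cdot\nabla_x$ and $\cK=\cT-\Delta_v$, and denote by
$S_t$ the semigroup solving $\cK q=0$. It consists of free transport
followed by convolution with a Gaussian of width $t^{3/2}$ in $x$ and
$t^{1/2}$ in $v$. In particular
\begin{equation}\label{eq:smoothing}
\|S_tq\|_*\lesssim t^{-6}\|q\|_\omega\qquad\text{for }0<t\le1 .
\end{equation}
The constants denoted by $C$, $c$ or hidden in $\lesssim$, and all
smallness thresholds, depend only on the function $b$ below.

\paragraph{Main assumptions.}

\begin{hyp}\label{hyp:B}
$B=\Phi(|v-v_*|)\,b(\cos\theta)$, where $\theta$ is the angle between
$\sigma$ and $v-v_*$. The function $b$ is nonnegative with
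$\int_{S^2}b\dd\sigma=1$. The function $\Phi$ is concave and
nondecreasing, with $0\le\Phi(s)\le1+s$.
\end{hyp}

This covers $\Phi(s)=s^\gamma$ for $0\le\gamma\le1$, and thus hard
spheres. A constant factor in $B$ can be absorbed into $f$. We will use
that $\Phi$ is subadditive and that $\Phi(js)\le j\Phi(s)$ for $j\ge1$.

\begin{hyp}\label{hyp:data}
The initial datum $f_0$ is a nonnegative function, or measure, with
finite moments $M=\int f_0$, $E=\int|v|^2f_0$ and $X=\int|x|^2f_0$.
\end{hyp}

\paragraph{Concept of solution.}
Let $f_{0,n}\ge0$ be bounded and compactly supported, and let them
converge weakly to $f_0$, with convergence of the three moments above.
Let $f_n$ solve
\begin{equation}\label{eq:approx}
\cK f_n=\frac{Q_n(f_n,f_n)}{1+\rho_{f_n}/n},\qquad f_n(0)=f_{0,n},
\end{equation}
where $Q_n$ has $\min\{\Phi,n\}$ in place of $\Phi$. The right hand side
is Lipschitz on nonnegative $L^1$ functions, so $f_n$ exists globally.
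By a \emph{DiPerna--Lions solution} we mean the limit in distributions
of any subsequence of $(f_n)$. Such limits exist because mass is
conserved. For data of finite entropy, the renormalised solutions of
\cite{DL} are obtained from approximations of this kind. We will not
need the renormalised formulation.

Our estimates are proved for \emph{regular solutions}. These are
nonnegative solutions $f\in C([0,1];L^1)$ of \eqref{eq:FPB} with kernel
$\kappa(t,x)B$, where $0\le\kappa\le1$ is measurable and $B$ satisfies
Hypothesis \ref{hyp:B}, such that
\[
\Phi,\quad\kappa\rho_f,\quad f,\quad
t\mapsto\textstyle\int\omega^kf(t)\dd z\ \ (k\ge1)
\qquad\text{are bounded.}
\]
The size of these bounds never enters our constants. For a regular
solution the factor $\kappa$ is understood to be included in $Q$ and
$\nu$. Each $f_n$ has these properties on bounded time intervals. This
follows from Gronwall's lemma and the standard estimate
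$Q^+(f,f)\lesssim\|\Phi\|_\infty\,\rho_f\|f\|_\infty$.

Since $\cT\omega+\Delta_v\omega\le6\omega$, a regular solution satisfies
$\|f(t)\|_\omega\le e^6\|f(0)\|_\omega$.

\paragraph{Main result.}

\begin{thm}\label{thm:main}
Assume Hypotheses \ref{hyp:B} and \ref{hyp:data}. There is a constant
$C$, depending only on $b$, with the following property. Every
DiPerna--Lions solution $f$ of \eqref{eq:FPB} is a classical solution
for
\[
t\ge T_*:=C\big(1+M^{1/3}+E^{1/4}+X^{1/6}\big),
\]
and for these times and all multiindices $\alpha,\alpha'$,
\begin{equation}\label{eq:main}
\|\partial_x^\alpha\partial_v^{\alpha'}f(t)\|_\infty\le
C^{1+|\alpha|+|\alpha'|}\,\alpha!\,\alpha'!\,
\Big(M+\frac Et+\frac X{t^3}\Big)\,t^{-6-\frac{3|\alpha|+|\alpha'|}2}.
\end{equation}
If $\Phi(s)=s$, the term $1$ can be omitted from $T_*$.
\end{thm}

The proof is completed at the end of Section \ref{sec:extinction}. For
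example, a point mass $M\delta_0$ of hard spheres satisfies
$\|f(t)\|_\infty\le CMt^{-6}$ for all $t\ge CM^{1/3}$. The rate $t^{-6}$
is optimal for every nonzero solution. Indeed, the second moments in $v$
and $x$ are $O(t)$ and $O(t^3)$, so half of the mass lies in a set of
volume $O(t^6)$.

The theorem has the following limitations.
\begin{enumerate}
\item It does not exclude singularities, or loss of uniqueness, before
the time $T_*$.
\item It concerns limits of \eqref{eq:approx}. We do not claim it for
every function satisfying the renormalised equation.
\item Soft potentials are not covered, since Lemma \ref{lem:Q} uses the
monotonicity of $\Phi$.
\end{enumerate}

\paragraph{Entropy.}
For a positive function $w$ of $v$, and with $d(p,q)=(p-q)\log(p/q)$, we
define
\[
I(w)=\int\frac{|\nabla_vw|^2}{w}\dd v,\qquad
D(w)=\frac14\iiint\kappa B\,d(ww_*,w'w'_*)\dd\sigma\dd v_*\dd v .
\]
Then $\int Q(w,w)\log w\dd v=-D(w)$. We will use the elementary
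inequalities
\begin{equation}\label{eq:elem}
p\le2q+3d(p,q),\qquad |p-q|\lesssim\sqrt{p\,d(p,q)}+d(p,q).
\end{equation}
The use of the first one to compare gain and loss terms is due to
Arkeryd \cite{Ark}.

The chain rule will be applied only to functions $0\le w\le f$, with $f$
regular, such that $\cK w$ is bounded and has all its moments bounded.
For these it follows by mollification. We will also have
$\cK w\ge-\nu(f)w$ after some time $t_0$. Unless $w(t_0)=0$, this gives a
Gaussian lower bound, so $|\log w|/\omega$ is bounded away from $t_0$.
This justifies the entropy identities.

\paragraph{Compensated integrability.}
Let $\bar v$ be the mean velocity of $w$, and set
\[
\Pi=\int(v-\bar v)\otimes(v-\bar v)\,w\dd v,\qquad
\Xi(w)=\Big(\det\int(1,v)\otimes(1,v)\,w\dd v\Big)^{1/3}
=(\rho_w\det\Pi)^{1/3}.
\]
This quantity is controlled by the following case of Serre's inequality.

\begin{lem}[{\cite[Theorem 2.3]{Serre}}]\label{lem:Serre}
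Let $\mathbb{A}\in L^{4/3}(\R^4)$ be a compactly supported field of
positive semidefinite symmetric $4\times4$ matrices. If its row-wise
divergence is a finite measure, then
$\int(\det\mathbb{A})^{1/3}\lesssim
\|\Div\mathbb{A}\|_{\mathcal{M}}^{4/3}$.
\end{lem}

\begin{lem}\label{lem:GN}
We have $\rho_w^{7/6}+\int w^{17/15}\dd v\lesssim I(w)+\Xi(w)$.
\end{lem}

\begin{proof}
For a unit vector $e$,
$\rho_w=-\int(v-\bar v)\cdot e\,\partial_ew\dd v\le(I\,e\cdot\Pi e)^{1/2}$.
Hence $\det\Pi\ge\rho_w^6/I^3$, that is, $\rho_w^{7/3}\le I\,\Xi$. The
Gagliardo--Nirenberg inequality for $\sqrt w$ gives
$\int w^{17/15}\lesssim I^{1/5}\rho_w^{14/15}\lesssim I+\rho_w^{7/6}$.
\end{proof}

\section{Pointwise small solutions}\label{sec:small}

The bilinear estimate in this section rests on the fact that two beams
with relative speed $V$ overlap for a time of order $1/V$. This is the
mechanism of Tartar \cite{Tar} and of Illner and Shinbrot \cite{ISh}.
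For a nonnegative measure $\mu$ on $\R^6$ let
\[
G_\mu(t,x,v)=\int\omega(x-y-tu,v-u)^{-10}\dd\mu(y,u).
\]
Given an interval $[t_0,t_1]\subseteq[0,1]$, we let $\cB=\cB[t_0,t_1]$
be the Banach space with norm
\[
\|g\|_\cB=\inf\big\{\|\mu\|_\omega:\ |g(t)|\le G_\mu(t)
\text{ for all }t\in[t_0,t_1]\big\}.
\]
Clearly $\|g(t)\|_*\lesssim\|g\|_\cB$. Sets of measures which are
bounded in $\|\cdot\|_\omega$ are tight. Therefore closed balls of $\cB$
are closed under weak convergence at each time.

\begin{lem}\label{lem:B}
For $s\in[t_0,t_1]$ we have
$\|\one_{t\ge s}S_{t-s}q\|_\cB\lesssim\|q\|_*$. Moreover
\begin{gather*}
\Big\|\int_{t_0}^tS_{t-s}q(s)\dd s\Big\|_\cB
\lesssim\int_{t_0}^{t_1}\|q(s)\|_*\dd s,\qquad
\Big\|\int_{t_0}^tS_{t-s}\nabla_vg(s)\dd s\Big\|_\cB\lesssim\|g\|_\cB,\\
\int_{t_0}^{t_1}\big(\|Q^+(g,h)\|_*+\|g\,\nu(h)\|_*\big)\dd t
\lesssim\|g\|_\cB\|h\|_\cB .
\end{gather*}
\end{lem}

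\begin{proof}
The inequality $\omega(z+z')\le2\omega(z)\omega(z')$ and the Gaussian
decay of the kernel give $S_{t-s}G_\mu(s)\lesssim G_\mu(t)$ for
$0\le s\le t\le1$. Using a Dirac mass for each unit cube, we can bound
$|q|\le G_\mu(s)$ with $\|\mu\|_\omega\lesssim\|q\|_*$. This proves the
first two estimates. The kernel of $S_r\nabla_v$ is bounded by
$Cr^{-1/2}$ times that of $S_r$ with doubled covariance, which gives the
third.

For the last one we may take $g=G_\mu$, $h=G_{\mu_1}$, $\kappa=1$ and
$\Phi(s)=1+s$. A translation of length at most $3$ changes $g$ and $h$
by a bounded factor. The collision terms commute with translations, so
the same is true of them, and their $\|\cdot\|_*$ norms are comparable
to their $\|\cdot\|_\omega$ norms. Since
$\omega(x,v')\le\omega(x,v)+\omega(x,v_*)$, integration in $x,v,v_*$
bounds the left hand side by
\[
C\iint\omega(y,u)\,\omega(y_1,u_1)
\int_0^1\frac{\jp{u-u_1}\dd t}{\jp{y-y_1+t(u-u_1)}^2}
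\dd\mu(y,u)\dd\mu_1(y_1,u_1).
\]
The integral in $t$ is bounded by an absolute constant.
\end{proof}

Analyticity follows by the parameter trick of Angenent \cite{Ang}, which
we apply to accelerated frames.

\begin{prp}\label{prp:analytic}
There is $\delta_0>0$ with the following property. Let
$f\in C([\frac12,1];L^1)$ solve \eqref{eq:FPB}, with
$\|f\|_\cB\le\delta_0$ and $\sup_t\|f(t)\|_\omega\le N$. Then
$\|\partial_z^\alpha f(1)\|_*\le C^{1+|\alpha|}\alpha!\,N$ for all
$\alpha$.
\end{prp}

\begin{proof}
Fix $\frac12\le t_1<t_2\le1$ and put $\ell=t_2-t_1$. Given $z=(y,u)$,
let $\gamma$ be the cubic polynomial with $(\gamma,\gamma')=0$ at $t_1$
and $(\gamma,\gamma')=z$ at $t_2$. It is linear in $z$, and
$|\gamma|+|\gamma'|+|\gamma''|\lesssim|z|/\ell^2$ on $[t_1,t_2]$. The
function $f_z=f(t,x+\gamma,v+\gamma')$ satisfies
\[
f_z(t)=S_{t-t_1}f(t_1)+\int_{t_1}^tS_{t-s}
\big[Q(f_z,f_z)+\gamma''\cdot\nabla_vf_z\big]\dd s .
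\]
Let $z$ be complex with $|z|\le c\ell^2$. By Lemma \ref{lem:B}, if $c$
and $\delta_0$ are small then the right hand side defines a contraction
on the ball of radius $C\delta_0$ in $\cB[t_1,t_2]$. Its fixed point is
holomorphic in $z$ and has norm $\lesssim\|f(t_1)\|_*$. For real $z$ the
function $f_z$ lies in this ball, so it is the fixed point. As
$f_z(t_2)=f(t_2,\cdot+z)$, Cauchy's estimates give
\begin{equation}\label{eq:Cauchy}
\|\partial_z^\alpha f(t_2)\|_*\le
C\,(C/\ell^2)^{|\alpha|}\alpha!\,\|f(t_1)\|_* .
\end{equation}
Averaging over cubes of side $r\le1$ shows that
$\|q\|_*\lesssim r^{-6}\|q\|_\omega+r\|\nabla q\|_*$. Taking for $r$ a
small multiple of $\ell^2$, we obtain
\[
\|f(t_2)\|_*\le C\ell^{-12}N+2^{-13}\|f(t_1)\|_* .
\]
Iteration along the times $\frac12+2^{-j-2}$, $j\ge0$, yields
$\|f(\frac34)\|_*\lesssim N$. We conclude by \eqref{eq:Cauchy} with
$t_1=\frac34$ and $t_2=1$.
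\end{proof}

\section{Two estimates on level sets}\label{sec:levels}

Our first estimate concerns functions of $v$ only. It bounds the number
of collisions suffered by particles in $\{w\le F\}$. The mass $\rho_w$,
which may be very large, does not appear on the right hand side.

\begin{lem}\label{lem:Q}
Let $w>0$ have finite mass and energy. Let $F,K>0$, and let
$0\le\Theta\le1$ satisfy $\int\Theta\dd v\le K^3$. Then
\begin{align}
\int_{\{w\le F\}}\Theta\,w\,\nu(w)\dd v
&\lesssim F^{2/3}(1+K)\,\Xi(w)+D(w),\label{eq:loss}\\
\int_{\{w\le F\}}\Theta\,|Q(w,w)|\dd v
&\lesssim F^{1/3}(1+K)^{1/2}\big(\Xi(w)D(w)\big)^{1/2}+D(w).
\label{eq:Q}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:elem} and the Cauchy--Schwarz inequality, \eqref{eq:Q}
follows from \eqref{eq:loss}. To prove the latter we may take
$\kappa=1$. Write $\rho=\rho_w$ and $p=\Theta w\one_{w\le F}$.

Choose $\theta_0>0$ so that the set of $\sigma$ with
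$\theta\in[\theta_0,\pi-\theta_0]$ has $b$-measure at least $\frac12$.
Put $C_1=5/\sin(\theta_0/2)$ and $\eta_0=C_1^{-10}/32$. There is $s_0>0$
such that some ball of radius $s_0$ carries mass at least
$(1-\eta_0)\rho$, while no ball of radius $s_0/2$ does. After a
translation, the former ball is centred at $0$.

\medskip\noindent\textbf{Step 1: the tail.}
Let $\Psi(s)=\int_{|v|>s}\Phi(|v|)w\dd v$. For $s\ge C_1s_0$ consider
the collisions with $|v|>s$, $|v_*|\le s_0$ and
$\theta\in[\theta_0,\pi-\theta_0]$. For these, $|v-v_*|\ge|v|/2$. Also
\[
|v'-v_*|=|v-v_*|\cos(\theta/2),\qquad
|v'_*-v_*|=|v-v_*|\sin(\theta/2),
\]
so that $|v'|,|v'_*|>s/C_1$. We integrate $ww_*\le2w'w'_*+3d$ over these
collisions against $B$, and exchange pre- and post-collisional variables
in the first term on the right. This gives
\[
\tfrac18\rho\Psi(s)\le
2\iint_{|v|,|v_*|>s/C_1}\Phi(|v-v_*|)\,ww_*+12D
\le4\eta_0\rho\,\Psi(s/C_1)+12D .
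\]
Thus $\rho\Psi(s)\le C_1^{-10}\rho\Psi(s/C_1)+96D$. Since
$\Psi(s_0)\le C_1\Phi(s_0)\rho+\Psi(C_1s_0)$, we first get
$\rho\Psi(s_0)\lesssim\rho^2\Phi(s_0)+D$. By iteration,
\[
\rho\Psi(js_0)\lesssim j^{-10}\rho^2\Phi(s_0)+D
\qquad\text{for all real }j\ge1 .
\]
In particular $\nu(w)\lesssim\rho\Phi(|v|)+\rho\Phi(s_0)+D/\rho$. Using
$p\le w$ on $\{|v|>js_0\}$, we deduce
\begin{equation}\label{eq:j}
\int p\,\nu(w)\dd v\lesssim
\rho\Phi(s_0)\Big(j\int_{|v|\le js_0}p\dd v+j^{-10}\rho\Big)+D .
\end{equation}

\medskip\noindent\textbf{Step 2: the choice of $j$.}
Let $y=F\min\{s_0,K\}^3/\rho$. The last integral in \eqref{eq:j} is
$\lesssim\rho\min\{1,j^3y\}$. We take $j=1$ if $y\ge1$, and
$j=y^{-1/14}$ otherwise. In both cases the bracket is
$\lesssim\rho y^{2/3}$. Since
$\Phi(s_0)\min\{s_0,K\}^2\le(1+K)s_0^2$, we find
\begin{equation}\label{eq:core}
\int p\,\nu(w)\dd v\lesssim F^{2/3}(1+K)\,\rho^{4/3}s_0^2+D .
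\end{equation}

\medskip\noindent\textbf{Step 3: the core.}
Let $\eta\le\eta_0/8$ be small, depending only on $b$. If
$\Pi\ge\eta^3\rho s_0^2\,\mathrm{Id}$, then
$\rho^{4/3}s_0^2\lesssim\Xi(w)$ and \eqref{eq:core} gives the result.

Otherwise, by Chebyshev's inequality, there is a slab $\Sigma$ of width
$2\eta s_0$ whose complement has mass at most $\eta\rho$. The pairs with
$|v-v_*|\ge s_0/2$ have $ww_*$-measure at least $\eta_0\rho^2$. For each
such pair, the set of $\sigma$ with $v'\in\Sigma$ has area $O(\eta)$, so
its $b$-measure is at most $\frac12$ if $\eta$ is small. We integrate
$ww_*\le2w'w'_*+3d$ over the collisions with $|v-v_*|\ge s_0/2$ and
$v'\notin\Sigma$, against $\Phi(s_0/2)\,b\le B$. This gives
\[
\tfrac12\eta_0\rho^2\Phi(s_0/2)\le2\eta\rho^2\Phi(s_0/2)+12D .
\]
Hence $\rho^2\Phi(s_0)\lesssim D$, and \eqref{eq:j} with $j=1$ gives the
result.
\end{proof}

The second estimate transfers regularity from $v$ to $x$, in the spirit
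of Bouchut \cite{Bou}. It tests the source only against functions with a
bounded integral in $v$, which is what Lemma \ref{lem:Q} allows. We
write $\delta_yu=u(t,x+y,v)-u(t,x,v)$.

\begin{lem}\label{lem:hypo}
Let $u\in L^1(\R^7)$ satisfy $0\le u\le1$, $\nabla_vu\in L^2$,
$\sup_t\|u(t)\|_1\le\fm$ and $\cK u=H\in L^1(\R^7)$. Assume that
\[
\int|H|\Theta\le A_0+A_1(1+K)^{1/2}
\]
for all $K>0$ and all $0\le\Theta\le1$ with
$\sup_{t,x}\int\Theta\dd v\le K^3$. Then, for $0<h\le1$ and
$|y|\le h^4$,
\[
\|\delta_yu\|_2^2\lesssim
h^2\big(\|\nabla_vu\|_2^2+\|u\|_1+A_0\big)+h^{-3}\fm^{1/3}A_1 .
\]
\end{lem}

\begin{proof}
Let $(k,\xi)$ be the Fourier variables of $(x,v)$, and let
$r_*=\fm^{1/3}h^{-2}$. The frequencies $|k|\le2h^{-3}$ contribute
$\lesssim h^2\|u\|_2^2\le h^2\|u\|_1$. Those with $|\xi|\ge1/h$
contribute $\lesssim h^2\|\nabla_vu\|_2^2$. Since
$|\hat u(t)|^2\le\fm\|u(t)\|_1$, those with $|k|\le2/r_*$ and
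$|\xi|\le1/h$ contribute $\lesssim\fm(r_*h)^{-3}\|u\|_1=h^3\|u\|_1$.

It remains to treat $|k|\ge2/r_0$, where $r_0=\min\{h^3,r_*\}$. Take a
Schwartz function $\psi$ on $\R^3$ such that $\hat\psi$ is real, even,
supported in $1\le|k|\le8$ and equal to $1$ on $2\le|k|\le4$. For
$r=2^{-j}r_0$, $j\ge0$, put $\psi_r=r^{-3}\psi(\cdot/r)$ and
$u_r=\psi_r*_xu$. We must bound $\sum_r\|u_r\|_2^2$.

Let $(\cU_su)(t,x,v)=u(t+s,x+sv,v)$. This is a unitary group, and on the
Fourier side it shifts $\xi$ by $sk$. Choose $s=2r/h\le2h^2$. On the
support of $\hat u_r$, the inequality $|\xi|\le1/h$ implies
$|\xi-sk|\ge1/h$. Therefore
\[
\|u_r\|_2\le\|\cU_su_r-u_r\|_2+2h\|\nabla_vu_r\|_2 .
\]
Since $\cT$ generates $\cU_s$,
\[
\|\cU_su_r-u_r\|_2^2=\int_0^s
\big\langle\Delta_vu_r+\psi_r*H,\ (\cU_{s-s'}-\cU_{-s'})u_r\big\rangle
\dd s' .
\]
For $|s'|\le s$ we have
$\|\nabla_v\cU_{s'}u_r\|_2\le\|\nabla_vu_r\|_2+16h^{-1}\|u_r\|_2$. So
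the term with $\Delta_v$ is
$\lesssim h^2\|\nabla_vu_r\|_2^2+h\|\nabla_vu_r\|_2\|u_r\|_2$. In the
other term, $H$ is tested against functions $\psi_r*\psi_r*\cU_{s'}u$.
These are bounded by a constant, and the integral in $v$ of their
modulus is $\lesssim\fm r^{-3}$. After Young's inequality,
\[
\|u_r\|_2^2\lesssim h^2\|\nabla_vu_r\|_2^2
+\frac rh\Big(A_0+A_1\big(1+\fm^{1/3}/r\big)^{1/2}\Big).
\]
We sum over $r$, using $r_0/h\le h^2$ and
$r_0+\fm^{1/6}r_0^{1/2}\le2\fm^{1/3}h^{-2}$.
\end{proof}

\section{Spatial regularity of the remainder}\label{sec:split}

In this section and the next, $f$ is a regular solution with
$\|f(0)\|_\omega\le\varepsilon$, and $\varepsilon$ is small. Let
$U(t,s)$ be the solution operator of $\cK+\nu(f)$. For $q\ge0$ we have
$0\le U(t,s)q\le S_{t-s}q$.

Given $t_0$ and $0\le g(t_0)\le f(t_0)$, the equation
\begin{equation}\label{eq:g}
\cK g+\nu(f)g=Q^+(g,g)
\end{equation}
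has a unique solution with $0\le g\le f$ on $[t_0,1]$. It is obtained by
monotone iteration, and it is unique by Gronwall's lemma in $L^1$. We
call $f=g+w$ a \emph{splitting}, and $w$ its \emph{remainder}. The
remainder satisfies
\begin{equation}\label{eq:w}
\cK w=Q(w,w)+R,\qquad R=Q^+(g,w)+Q^+(w,g)-w\,\nu(g).
\end{equation}
In particular $w(t)\ge U(t,s)w(s)$ for $t\ge s$. If $\varphi(t,x,\cdot)$
is a linear combination of $1$, $v$ and $|v|^2$, then
\begin{equation}\label{eq:weak}
\ddt\int\varphi w\dd z=\int(\cT\varphi+\Delta_v\varphi)\,w\dd z
+\int\varphi\,g\,\nu(w)\dd z .
\end{equation}

\subsection{Stability}

The next proof uses the multiplier of Lions and Perthame \cite{LP} in a
moving frame.

\begin{lem}\label{lem:stab}
There is $\delta_1\in(0,1)$ such that, if
$\|g\|_\cB\le\delta\le\delta_1$ and $t_0+\tau\le1$, then
\[
J:=\int_{t_0}^{t_0+\tau}\!\!\int\omega\,g\,\nu(w)\dd z\dd t
\lesssim\delta\big(\|w(t_0)\|_1+\tau^2\|w(t_0)\|_\omega\big).
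\]
Moreover $\|w(t)\|_\omega\lesssim\|w(t_0)\|_\omega$ on $[t_0,1]$.
\end{lem}

\begin{proof}
Let $M_w$ and $N_w$ be the suprema of $\|w\|_1$ and $\|w\|_\omega$ on
$[t_0,t_0+\tau]$, and let $P=(M_wN_w)^{1/2}$. By \eqref{eq:weak},
\begin{equation}\label{eq:MN}
M_w\le\|w(t_0)\|_1+J,\qquad N_w\lesssim\|w(t_0)\|_\omega+J .
\end{equation}
Since $g\le G_\mu$ with $\|\mu\|_\omega\le2\delta$, we have
$J\lesssim\delta\sup_{y,u}J_{y,u}$, where
\[
J_{y,u}=\int_{t_0}^{t_0+\tau}\!\!\int\frac{\jp{v-u}}{\jp{Y}^3}\,w
\dd z\dd t,\qquad Y=x-y-tu .
\]
If $|u|\le1/\tau$, then $J_{y,u}\lesssim M_w+\tau P$.

If $|u|>1/\tau$, the region $|v|\ge|u|/2$ contributes $\lesssim\tau P$.
On the rest, $\jp{v-u}\lesssim|v-u|^2/|u|$. The function
$\varphi=(v-u)\cdot Y/\jp{Y}$ satisfies
$\cT\varphi\ge|v-u|^2\jp{Y}^{-3}$ and $\Delta_v\varphi=0$. So
\eqref{eq:weak} gives
\[
\int_{t_0}^{t_0+\tau}\!\!\int\frac{|v-u|^2}{\jp{Y}^3}\,w\dd z\dd t
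\lesssim P+|u|(M_w+J).
\]
In all cases $J_{y,u}\lesssim M_w+J+\tau P\lesssim M_w+J+\tau^2N_w$. We
insert \eqref{eq:MN} and absorb $J$, which is finite, into the left hand
side. The last statement then follows from \eqref{eq:MN}.
\end{proof}

From now on all splittings satisfy $\|g\|_\cB\le\delta_1$. As
$\jp{x}\jp{v}\le\omega$, this implies
\begin{equation}\label{eq:gpoint}
\jp{v}g\lesssim1,\qquad\int\jp{v}g\dd v\lesssim\frac1{\jp{x}},\qquad
\int|R|\dd v\le3\int g\,\nu(w)\dd v
\lesssim\frac1{\jp{x}}\int\jp{v}w\dd v .
\end{equation}

\subsection{Local bounds}

For $L=1,2,4,\dots$ let $\Omega_L=\{L/8\le\jp{x}\le8L\}$. We fix smooth
functions $\zeta_L$, $\tilde\zeta_L$ of $x$, with values in $[0,1]$,
support in $\Omega_L$ and gradients $O(1/L)$. We require that
$\sum_L\zeta_L=1$ and that $\tilde\zeta_L=1$ on $\supp\zeta_L$. Given
$N\ge\|w(t_0)\|_\omega$, we abbreviate
\[
\lambda=N/L,\qquad m=N/L^2 .
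\]
By Lemma \ref{lem:stab}, for all $t\in[t_0,1]$,
\begin{equation}\label{eq:local}
\int_{\Omega_L}\int(1+|v|/L)^2w\dd v\dd x\lesssim m .
\end{equation}

\begin{lem}\label{lem:Xi}
We have
$\int_{t_0}^1\int\zeta_L\,\Xi(w)\dd x\dd t\lesssim m^{1/3}\lambda
=N^{4/3}L^{-5/3}$.
\end{lem}

\begin{proof}
Let $V=(1,v/L)$. We apply Lemma \ref{lem:Serre} to
\[
\mathbb{A}(t,y)=\one_{[t_0,1]}(t)\,\tilde\zeta_L(Ly)
\int V\otimes V\,w(t,Ly,v)\dd v .
\]
By \eqref{eq:weak}, $\Div\mathbb{A}$ consists of the jumps at $t_0$ and
$1$ and of
$\int V\,[\,w\,v\cdot\nabla\tilde\zeta_L+\tilde\zeta_L\,g\,\nu(w)]\dd v$.
By \eqref{eq:local} and Lemma \ref{lem:stab}, its total mass in the
variables $(t,y)$ is $\lesssim L^{-3}m$. On the other hand,
\[
\iint(\det\mathbb{A})^{1/3}\dd y\dd t
=L^{-5}\int_{t_0}^1\!\int\tilde\zeta_L^{4/3}\,\Xi(w)\dd x\dd t .
\]
The last integral is therefore $\lesssim Lm^{4/3}=m^{1/3}\lambda$.
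\end{proof}

The next lemma is the reason why the initial entropy plays no role.

\begin{lem}\label{lem:integr}
If $\varepsilon$ is small, then
$\int_{1/4}^1\int\big(\rho_f^{7/6}+\int f^{17/15}\dd v\big)\dd x\dd t
\le1$.
\end{lem}

\begin{proof}
Let $Z=\int_0^1t^2\int(I(f)+\Xi(f))\dd x\dd t$ and
$\mathcal{H}(t)=\int f\log f\dd z$. The entropy identity, and Lemma
\ref{lem:Xi} with $g=0$, give
\[
Z\le2\int_0^1t\,\mathcal{H}(t)\dd t-\mathcal{H}(1)+C\varepsilon^{4/3}.
\]
In particular $Z$ is finite. Since $\omega^{-4}$ is integrable,
\begin{equation}\label{eq:45}
\int f^{4/5}\dd z\lesssim\|f\|_\omega^{4/5},
\end{equation}
so $-\mathcal{H}(1)\lesssim\varepsilon^{4/5}$. Also
$\mathcal{H}\lesssim\int f^{16/15}\le
\varepsilon^{1/2}(\int f^{17/15})^{1/2}$. By Lemma \ref{lem:GN},
$Z\lesssim\varepsilon^{4/5}+(\varepsilon Z)^{1/2}$. Hence
$Z\lesssim\varepsilon^{4/5}$, and we apply Lemma \ref{lem:GN} once more.
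\end{proof}

In the rest of this section $t_0\in[\frac14,\frac12]$, $w(t_0)\ne0$, $N$
is small, and
\[
\tau=N^{1/100},\qquad\Lambda=\log(1/\lambda).
\]
We fix cutoffs $\chi,\tilde\chi$ in $t$, with values in $[0,1]$, support
in $(t_0,t_0+3\tau)$ and derivatives $O(1/\tau)$. We require that
$\chi=1$ on $[t_0+\tau,t_0+2\tau]$ and that $\tilde\chi=1$ on
$\supp\chi$. Note that $m\ge\lambda^2$, $\tau\ge\lambda$ and
$L\le1/\lambda$.

\begin{lem}\label{lem:entropy}
We have $\iint\chi\zeta_L\,(I(w)+D(w))\dd x\dd t\lesssim m\Lambda$.
\end{lem}

\begin{proof}
With $\varphi=\tilde\chi\tilde\zeta_L$, equation \eqref{eq:w} gives
\begin{equation}\label{eq:ent}
\iint\varphi\,(I+D)=\iiint(\cT\varphi)\,w\log w
+\iiint\varphi\,R\,(1+\log w).
\end{equation}
By the symmetries of the collision integral,
\[
\int R\,(1+\log w)\dd v=\iiint\kappa B\,gw_*
\Big(1+\log f+\log\frac{w'w'_*}{fw_*}\Big)\dd\sigma\dd v_*\dd v .
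\]
Where $w'w'_*\ge9fw_*$, we have $gw_*\le\frac18(w'w'_*-ww_*)$, and the
last logarithm is at most $\log(w'w'_*/ww_*)$. Elsewhere it is at most
$\log9$. Thus
\[
\int R\,(1+\log w)\dd v\le\tfrac12D(w)
+C\int g\,\nu(w)\big(1+\log(1+f)\big)\dd v .
\]
We use $\log(1+f)\le\log(1+a)+f/a$ with $a=L(1+\rho_f)$. By
\eqref{eq:gpoint}, on $\Omega_L$ the last integral is
$\lesssim L^{-1}\log(2a)\int\jp{v}w\dd v$. So \eqref{eq:ent} yields
\[
\iint\varphi\,(I+D)\lesssim\int_{t_0}^{t_0+3\tau}\!\!\int_{\Omega_L}\int
\Big(\frac1\tau+\frac{|v|}L\Big)\,w\,\big(|\log w|+\log(2a)\big).
\]
The last factor is $\lesssim\Lambda+\mathcal{E}$, where
\[
\mathcal{E}=|\log w|\,\one_{w\notin[\lambda^{150},\lambda^{-150}]}
+(\log\rho_f)\,\one_{\rho_f>\lambda^{-150}} .
\]
By \eqref{eq:local}, the term $\Lambda$ contributes $\lesssim m\Lambda$.
Since $w\le f$, Lemma \ref{lem:integr} and \eqref{eq:45} give
\[
\iiint w\,\mathcal{E}^2\lesssim\lambda^{10}
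\Big(\iiint\big(f^{4/5}+f^{17/15}\big)+\iint\rho_f^{7/6}\Big)
\lesssim\lambda^{10}.
\]
By the Cauchy--Schwarz inequality, $\mathcal{E}$ contributes
$\lesssim\tau^{-1}\lambda^5\le m$.
\end{proof}

\subsection{A modulus of continuity}

\begin{prp}\label{prp:modulus}
For every $L$ and every $|y|\le\lambda^{1/4}$,
\[
\|\delta_y(\chi\zeta_Lw)\|_{L^1(\R^7)}\lesssim m\,\lambda^{1/20}.
\]
\end{prp}

\begin{proof}
Fix a smooth nondecreasing function $\beta$ with $\beta=0$ on $[0,1]$
and $\beta=1$ on $[2,\infty)$. Let $u_F=\chi\zeta_L\,\beta(w/F)$. There
is a constant $c_\beta$ such that
\[
\chi\zeta_Lw=c_\beta\int_0^\infty u_F\dd F .
\]
The levels $F<\lambda^{150}$ contribute at most
$\min\{w,\lambda^{150}\}\le\lambda^{30}f^{4/5}$ to this integral. The
levels $F>\lambda^{-150}$ contribute at most $\lambda^{20}f^{17/15}$. In
$L^1$ both are $\lesssim\lambda^{20}\le m\lambda$.

For the other levels we apply Lemma \ref{lem:hypo} to $u_F$. By
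\eqref{eq:local} and Lemma \ref{lem:entropy}, we can take $\fm=Cm/F$,
and
\[
F\|u_F\|_1\le F\,|\{u_F>0\}|\lesssim m,\qquad
F\|\nabla_vu_F\|_2^2\lesssim m\Lambda .
\]
The chain rule shows that $H=\cK u_F$ satisfies
\[
F|H|\lesssim\chi\zeta_L\one_{w\le2F}
\Big(|Q(w,w)|+|R|+\frac{|\nabla_vw|^2}w\Big)+w\,|\cT(\chi\zeta_L)| .
\]
By \eqref{eq:gpoint}, \eqref{eq:local} and Lemma \ref{lem:entropy}, the
last three terms have integral $\lesssim m\Lambda$. For the first one we
use \eqref{eq:Q}, the Cauchy--Schwarz inequality in $(t,x)$, and Lemmas
\ref{lem:Xi} and \ref{lem:entropy}. The hypothesis of Lemma
\ref{lem:hypo} then holds with
\[
FA_0=Cm\Lambda,\qquad
FA_1=CF^{1/3}\big(m^{1/3}\lambda\cdot m\Lambda\big)^{1/2}.
\]
The powers of $F$ cancel in the product
$F\fm^{1/3}A_1=Cm(\lambda\Lambda)^{1/2}$. With $h=\lambda^{1/16}$ we
obtain
\[
F\|\delta_yu_F\|_2^2\lesssim m\Lambda\,(h^2+h^{-3}\lambda^{1/2})
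\lesssim m\Lambda\lambda^{1/8}.
\]
The function $\delta_yu_F$ vanishes outside a set of measure $Cm/F$, so
$F\|\delta_yu_F\|_1\lesssim m\Lambda^{1/2}\lambda^{1/16}$. Integrating
against $\mathrm{d}F/F$ over $[\lambda^{150},\lambda^{-150}]$ gives the
bound $m\Lambda^{3/2}\lambda^{1/16}\lesssim m\lambda^{1/20}$.
\end{proof}

\section{Extinction of the remainder}\label{sec:extinction}

Proposition \ref{prp:modulus} implies that, at a suitable time, most
particles of $w$ are about to travel without colliding.

\begin{lem}\label{lem:escape}
Consider a splitting on $[t_0,1]$, with $t_0\in[\frac14,\frac12]$. Let
$N\ge\|w(t_0)\|_\omega$ be small, and let $\tau=N^{1/100}$. Then there
exist $t_1\in[t_0+\tau,t_0+3\tau]$ and a function $0\le q\le w(t_1)$
such that
\[
\|q\|_*\lesssim N^{1/2},\qquad
\int\jp{x}^2\big(w(t_1)-q\big)\dd z\lesssim\tau^3N .
\]
\end{lem}

\begin{proof}
If $w(t_0)=0$, then $w=0$ by Lemma \ref{lem:stab} and we take $q=0$.
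Otherwise let $w_L=\zeta_Lw$, and let $\bar w_L$ be the average of its
translates in $x$ over the ball $|y|\le\lambda^{1/4}$. By Proposition
\ref{prp:modulus},
\[
\int_{t_0+\tau}^{t_0+2\tau}\sum_LL^2\|w_L-\bar w_L\|_1\dd t
\lesssim N^{21/20}.
\]
Hence at some time $s\in[t_0+\tau,t_0+2\tau]$ the sum is
$\lesssim\tau^{-1}N^{21/20}\le\tau^3N$. We define
\[
t_1=s+\tau^3,\qquad q=U(t_1,s)\,w(s).
\]
Then $q\le w(t_1)$, and \eqref{eq:smoothing} gives
$\|q\|_*\lesssim\tau^{-18}N\le N^{1/2}$.

To bound $q$ from below, let
$q_L(t)=U(t,s)\min\{w_L(s),\bar w_L(s)\}$. We have
$\sum_Lq_L(t)\le w(t)$ and $\sum_Lq_L(t_1)\le q$. Consider
\[
W(t)=\sum_L\int\jp{x}^2\tilde\zeta_L\,q_L(t)\dd z .
\]
By the choice of $s$, $W(s)\ge\int\jp{x}^2w(s)\dd z-C\tau^3N$. Moreover
\[
W'\ge-C\int\jp{x}|v|\,w\dd z-\int\jp{x}^2w\,\nu(g)\dd z
-C\sum_LL^2\int_{\Omega_L}\int q_L\,\nu(w)\dd v\dd x .
\]
The first two integrals are $\lesssim N$, by \eqref{eq:gpoint} and the
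identity $\int w\,\nu(g)\dd v=\int g\,\nu(w)\dd v$.

For the third term, note that $q_L(t)\le S_{t-s}\bar w_L(s)$, and that
$S_{t-s}$ commutes with translations in $x$. With \eqref{eq:local} this
gives
\[
\sup_x\int(1+|v|/L)\,q_L\dd v\lesssim\lambda^{-3/4}m .
\]
Since $1+|v-v_*|\le L(1+|v|/L)(1+|v_*|/L)$ and $Lm=\lambda$, we get
\[
L^2\int_{\Omega_L}\int q_L\,\nu(w)\dd v\dd x
\lesssim L^3\lambda^{-3/4}m^2=N\lambda^{1/4},
\]
whose sum over $L$ is $\lesssim N$. Therefore $W'\ge-CN$, and
\[
\int\jp{x}^2q\dd z\ge W(t_1)\ge\int\jp{x}^2w(s)\dd z-C\tau^3N .
\]
Finally, \eqref{eq:weak} and \eqref{eq:gpoint} give
$\ddt\int\jp{x}^2w\dd z\lesssim N$. Hence
$\int\jp{x}^2w(t_1)\le\int\jp{x}^2w(s)+C\tau^3N$, and the lemma follows.
\end{proof}

\begin{thm}\label{thm:eps}
There is $\varepsilon_0>0$ such that every regular solution with
$\|f(0)\|_\omega\le\varepsilon\le\varepsilon_0$ satisfies
$\|f\|_{\cB[1/3,1]}\lesssim\varepsilon^{1/2}$.
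\end{thm}

\begin{proof}
We begin at time $\frac14$ with $g=0$ and $w=f$. By a \emph{transfer} we
mean applying Lemma \ref{lem:escape} and restarting the splitting at the
time $t_1$, with $g(t_1)+q$ in place of $g(t_1)$. After transfers
$(t_j,q_j)$, $1\le j\le k$, the function $g$ solves
\[
g(t)=\sum_{t_j\le t}U(t,t_j)\,q_j
+\int_{1/4}^tU(t,s)\,Q^+(g,g)(s)\dd s .
\]
It is the increasing limit of the Picard iterates starting from $0$.
Since $U(t,s)\le S_{t-s}$, Lemma \ref{lem:B} shows that
\begin{equation}\label{eq:seeds}
\|g\|_\cB\le C\sum_j\|q_j\|_*
\end{equation}
whenever this sum is small.

\medskip\noindent\textbf{Two transfers halve the remainder.}
Suppose that $\|w(t_0)\|_\omega\le N$, and that $\|g\|_\cB\le\delta$
throughout. Let $\tau=N^{1/100}$. After one transfer, at a time $t_1$,
the new remainder $w_1$ satisfies
\[
\int\jp{x}^2w_1(t_1)\dd z\lesssim\tau^3N,\qquad
\|w_1(t_1)\|_\omega\lesssim N .
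\]
A second transfer takes place at a time $t_2$ with $t_2-t_1$ comparable
to $\tau$. It leaves a remainder $w_2(t_2)\le w_1(t_2)$ with
$\int\jp{x}^2w_2(t_2)\dd z\lesssim\tau^3N$.

It remains to estimate the energy of $w_2(t_2)$. We use \eqref{eq:weak}
for $w_1$, with $\varphi=|x-(t-t_1)v|^2$. Here $\cT\varphi=0$,
$\Delta_v\varphi=6(t-t_1)^2$ and $\varphi\le2\omega$. By Lemma
\ref{lem:stab},
\[
\int|x-(t_2-t_1)v|^2w_1(t_2)\dd z
\lesssim\tau^3N+\delta\,(\tau^3N+\tau^2N).
\]
At time $t_2$ we have $\tau^2|v|^2\lesssim|x|^2+\varphi$. Consequently
\[
\|w_2(t_2)\|_\omega\le C(\tau+\delta)N\le N/2,
\]
provided that $N$ and $\delta$ are small.

\medskip\noindent\textbf{Iteration.}
We apply this step with $N_k=2^{-k}e^6\varepsilon$, for $k=0,1,\dots$.
The total time used is
$\lesssim\sum_kN_k^{1/100}\lesssim\varepsilon^{1/100}$. The norms
$\|q_j\|_*$ add up to at most
$C\sum_kN_k^{1/2}\lesssim\varepsilon^{1/2}$. By induction and
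\eqref{eq:seeds}, if $\varepsilon_0$ is small then all transfers occur
before the time $\frac13$, and we can take $\delta=C\varepsilon^{1/2}$
at every stage.

For each $k$ we thus have a splitting $f=g+w$ on $[\frac13,1]$, with
$\|g\|_\cB\lesssim\varepsilon^{1/2}$ and, by Lemma \ref{lem:stab},
$\sup_t\|w(t)\|_\omega\lesssim N_k$. Letting $k\to\infty$ proves the
theorem.
\end{proof}

\begin{rem}
One transfer controls only the spatial moment of the remainder. Its
energy is reduced by the second transfer through the virial identity for
$|x-tv|^2$. This step, like Lemma \ref{lem:Xi}, uses that the particles
move in the whole space.
\end{rem}

The main theorem now follows by scaling.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $T\ge T_*$ define
\[
f_n^T(t,x,v)=T^3f_n(Tt,T^{3/2}x,T^{1/2}v),
\]
and define $f^T$ in the same way. Then $f_n^T$ is a regular solution,
with $\Phi$ replaced by $T^{-1/2}\min\{\Phi(T^{1/2}s),n\}$. This
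function satisfies Hypothesis \ref{hyp:B} if $T\ge1$, and for every
$T>0$ if $\Phi(s)=s$. Moreover
\[
\|f_n^T(0)\|_\omega\to\varepsilon_T:=MT^{-3}+ET^{-4}+XT^{-6}.
\]
We can make $\varepsilon_T$ as small as we wish by enlarging the
constant in $T_*$. By Theorem \ref{thm:eps}, for large $n$ the norm of
$f_n^T$ in $\cB[\frac13,1]$ is at most $\delta_0$.

We now pass to the limit. The integrals $\int\jp{v}f_n^T\dd v$ are
uniformly bounded on $[\frac13,1]\times\R^3$, so the collision terms are
bounded in $L^\infty([\frac13,1];L^1)$. Hence
$f_n^T(t)=S_rf_n^T(t-r)+O(r)$ in $L^1$. For $r>0$, the operator $S_r$
maps bounded sets for $\|\cdot\|_\omega$ into relatively compact subsets
of $L^1$. It follows that $(f_n^T)$ is relatively compact in
$C([\frac12,1];L^1)$. So the subsequence defining $f$ converges to $f^T$
in this space, and by the moment bound also with the weight $\jp{v}$.

The factors $(1+\rho_{f_n}/n)^{-1}$ tend to $1$ uniformly on this
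interval, and
\begin{equation}\label{eq:L1}
\|Q(g,h)\|_1+\|Q(h,g)\|_1\lesssim
\|\jp{v}g\|_1\,\sup_x\int\jp{v}|h|\dd v .
\end{equation}
Thus the collision terms converge in $L^1$. The limit $f^T$ solves
\eqref{eq:FPB} on $[\frac12,1]$, with $T^{-1/2}\Phi(T^{1/2}s)$ in place
of $\Phi$. It satisfies $\|f^T\|_\cB\le\delta_0$ and
$\|f^T(t)\|_\omega\le e^6\varepsilon_T$. Proposition \ref{prp:analytic}
gives
\[
\|\partial_z^\alpha f^T(1)\|_*\le C^{1+|\alpha|}\alpha!\,\varepsilon_T .
\]
In the original variables this implies \eqref{eq:main} at $t=T$.

Finally, $f$ is continuous in time with values in $L^1$, and all its
derivatives in $(x,v)$ are bounded in $\|\cdot\|_*$, locally uniformly
in $t\ge T_*$. By \eqref{eq:L1} and the Leibniz rule, $Q(f,f)$ is
continuous in time with values in $L^1$ and has all its derivatives in
$(x,v)$ bounded in $L^1$. Interpolation and the Sobolev embedding show
that $\nabla_xf$, $\nabla_v^2f$ and $Q(f,f)$ are continuous in
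$(t,x,v)$. Then so is $\partial_tf$, and $f$ is a classical solution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ang} S.~B. Angenent, Nonlinear analytic semiflows,
\emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990), 91--107.

\bibitem{Ark} L.~Arkeryd, Loeb solutions of the Boltzmann equation,
\emph{Arch. Rational Mech. Anal.} 86 (1984), 85--97.

\bibitem{Bou} F.~Bouchut, Hypoelliptic regularity in kinetic equations,
\emph{J. Math. Pures Appl.} 81 (2002), 1135--1159.

\bibitem{Cal} C.~P. Calder\'on, Existence of weak solutions for the
Navier--Stokes equations with initial data in $L^p$,
\emph{Trans. Amer. Math. Soc.} 318 (1990), 179--200.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions, On the
Fokker--Planck--Boltzmann equation, \emph{Comm. Math. Phys.} 120 (1988),
1--23.

\bibitem{GH} W.~Golding and C.~Henderson, Global smooth solutions to the
inhomogeneous Landau--Fermi--Dirac equation, arXiv:2608.31071.

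\bibitem{HLN} S.-Y. Ha, H.~Lee and S.~E. Noh, $L^1$-continuous
dependence of mild solutions to the Fokker--Planck--Boltzmann equation,
\emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 2 (2007), 893--905.

\bibitem{Ham} K.~Hamdache, Estimations uniformes des solutions de
l'\'equation de Boltzmann par les m\'ethodes de viscosit\'e artificielle
et de diffusion de Fokker--Planck,
\emph{C. R. Acad. Sci. Paris S\'er. I} 302 (1986), 187--190.

\bibitem{ISh} R.~Illner and M.~Shinbrot, The Boltzmann equation: global
existence for a rare gas in an infinite vacuum,
\emph{Comm. Math. Phys.} 95 (1984), 217--226.

\bibitem{IS} C.~Imbert and L.~Silvestre, Global regularity estimates for
the Boltzmann equation without cut-off, \emph{J. Amer. Math. Soc.} 35
(2022), 625--703.

\bibitem{Leray} J.~Leray, Sur le mouvement d'un liquide visqueux
emplissant l'espace, \emph{Acta Math.} 63 (1934), 193--248.

\bibitem{LM} H.-L. Li and A.~Matsumura, Behaviour of the
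Fokker--Planck--Boltzmann equation near a Maxwellian,
\emph{Arch. Ration. Mech. Anal.} 189 (2008), 1--44.

\bibitem{LP} P.-L. Lions and B.~Perthame, Lemmes de moments, de moyenne
et de dispersion, \emph{C. R. Acad. Sci. Paris S\'er. I} 314 (1992),
801--806.

\bibitem{Serre} D.~Serre, Divergence-free positive symmetric tensors and
fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35
(2018), 1209--1234.

\bibitem{Tar} L.~Tartar, Some existence theorems for semilinear
hyperbolic systems in one space variable, MRC Technical Summary Report,
University of Wisconsin, 1980.

\bibitem{XWW} L.~Xiong, T.~Wang and L.~Wang, Global existence and decay
of solutions to the Fokker--Planck--Boltzmann equation, arXiv:1306.3079.

\bibitem{Zhu} Y.~Zhu, Unconditional pointwise bounds for the hard-sphere
Boltzmann equation in space dimension one, arXiv:2612.02164.

\end{thebibliography}

\end{document}
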